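\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\begin{document}
\title[A Lefschetz theorem for spaces of rational curves]
{A Lefschetz theorem for spaces of rational curves in complete intersections}
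\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $V$ be a complex vector space of dimension $n+1$, and let $X\subset\PP^n=\PP(V)$ be the subscheme defined by $s\geq 1$ forms $F_1,\dots,F_s$ of positive degrees $d_1,\dots,d_s$. We set
$$|d|=d_1+\dots+d_s,\qquad N=n-s,\qquad \iota=n+1-|d|.$$
When $X$ is a complete intersection, $N$ is its dimension and $\iota$ is its index. By the Lefschetz hyperplane theorem, $X$ has the cohomology of $\PP^n$ in degrees less than $N$. Debarre and Manivel \cite{DM} proved an analogue for the schemes of linear spaces in $X$. For the scheme $F(X)$ of lines in a Fano complete intersection, it reads as follows.

\medskip
\noindent{\bf Theorem 1} {\em Assume that $X$ is general and $\iota\geq1$. The restriction map $H^j(G(2,V),\QQ)\to H^j(F(X),\QQ)$ is bijective for $j<N-2$ and injective for $j=N-2$.}
\medskip

An integral version is given in \cite{Di}. The Picard numbers which Theorem 1 leaves undetermined were computed, for very general $X$, in \cite{BD} and \cite{J}.

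It is natural to ask for the same results for rational curves of any degree. For $e\geq1$ and $m\geq0$, let $\cM_{0,m}(X,e)$ be the Kontsevich stack of $m$-pointed stable maps of genus $0$ and degree $e$ to $X$ (see \cite{FP}). When $e$ and $m$ are fixed, we write $\cM(X)$. For a general hypersurface, the work of Harris, Roth and Starr \cite{HRS} and of Riedl and Yang \cite{RY} shows that $\cM(X)$ is irreducible of the expected dimension as soon as $\iota\geq3$. Its cohomology is well understood when $X$ is a projective space or a Grassmannian (\cite{P}, \cite{GP}, \cite{O}). There are also results on the uncompactified spaces of maps, for hypersurfaces of very low degree \cite{BS} and in the limit of large degree \cite{Sta}. For hypersurfaces of degree at least $3$ and arbitrary $e$, however, even the second Betti number and the Picard number of $\cM(X)$ seem to have been unknown. The stack $\cM(X)$ is still the zero locus of a section of a vector bundle on $\cM(\PP^n)$. But for $e\geq2$ it is usually singular, and the ambient space is no longer homogeneous.

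Our main result is that the range of Theorem 1 persists in every degree $e$, without any assumption on the equations. Integral cohomology always means that of the stack; rational cohomology is the same as that of the coarse moduli space.

\medskip
\noindent{\bf Theorem 2} {\em Let $F_1,\dots,F_s$ be arbitrary forms with $\iota\geq3$. For all $e\geq1$ and $m\geq0$, the restriction map
$$H^j(\cM_{0,m}(\PP^n,e),\ZZ)\longrightarrow H^j(\cM_{0,m}(X,e),\ZZ)$$
is bijective for $j<N-2$, and injective with torsion-free cokernel for $j=N-2$.}
\medskip

We also determine the first group in which new classes appear. Let $\pi$ be the universal curve over $\cM(X)$, let $\ev$ be the universal map, and let
$$\Phi=\pi_*\ev^*\colon H^N(X,\QQ)\longrightarrow H^{N-2}(\cM(X),\QQ)$$
be the Abel--Jacobi map.

\medskip
\noindent{\bf Theorem 3} {\em Let $X$ be a smooth complete intersection with $N\geq3$ and $\iota\geq3$. For all $e\geq1$ and $m\geq0$, restriction and $\Phi$ induce an isomorphism
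$$H^{N-2}(\cM_{0,m}(\PP^n,e),\QQ)\oplus H^N(X,\QQ)_{\prim}\ \xrightarrow{\ \sim\ }\ H^{N-2}(\cM_{0,m}(X,e),\QQ).$$}

In particular the range in Theorem 2 is optimal, for every $e$ and $m$, whenever $X$ is a smooth complete intersection with nonzero primitive cohomology.

\begin{exam}
Let $X\subset\PP^5$ be any smooth cubic fourfold. Then $N=4$ and $\iota=3$, and Theorem 3 gives
$$H^2(\cM_{0,0}(X,e),\QQ)\simeq\QQ^{\lfloor e/2\rfloor+1}\oplus H^4(X,\QQ)_{\prim}.$$
The second Betti number is $23+\lfloor e/2\rfloor$. For $e=1$ this is the isomorphism of Beauville and Donagi \cite{BD}, with rational coefficients.
\end{exam}

\begin{exam}
Let $X\subset\PP^6$ be any smooth cubic fivefold. The odd cohomology of $\cM(\PP^6)$ vanishes \cite{GP}. Hence $\Phi\colon H^5(X,\QQ)\to H^3(\cM(X),\QQ)$ is an isomorphism, and the intermediate Jacobian of $X$ is determined up to isogeny by the space of rational curves of any given degree.
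\end{exam}

\begin{exam}
Let $X\subset\PP^{2k+1}$ be a smooth hypersurface of degree $2k-1$ containing a $k$-plane, with $k\geq3$. The curves in this plane form a family of dimension $(k+1)(e+1)-4$, which for large $e$ exceeds the expected dimension $3e+2k-3$. Theorems 2 and 3 nevertheless apply.
\end{exam}

As an application we obtain theorems of Grothendieck--Lefschetz and Noether--Lefschetz type. By \cite[Proposition 2]{P}, the Picard number of $\cM_{0,m}(\PP^n,e)$ is
$$\rho_{e,0}=\Big\lfloor \frac e2\Big\rfloor+1,\qquad \rho_{e,m}=(e+1)2^{m-1}-\binom m2\quad(m\geq1).$$

\medskip
\noindent{\bf Theorem 4} {\em Assume that $\iota\geq3$, and let $e\geq1$ and $m\geq0$.
\begin{itemize}
\item[1)] If $N\geq5$, the Picard number of $\cM_{0,m}(X,e)$ is $\rho_{e,m}$.
\item[2)] If $X$ is a smooth complete intersection of dimension $4$, this Picard number is $\rho_{e,m}+r$, where $r$ is the rank of the group of primitive Hodge classes in $H^4(X,\QQ)$. For very general $X$ we have $r=0$, except for a quadric $(r=1)$ and an intersection of two quadrics $(r=7)$.
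\item[3)] If $X$ is a very general hypersurface of degree $3\leq d\leq n-2$, then $\cM_{0,m}(X,e)$ is normal, and restriction is an isomorphism
$$\Pic\cM_{0,m}(\PP^n,e)\xrightarrow{\ \sim\ }\Pic\cM_{0,m}(X,e).$$
\end{itemize}}
\medskip

The proofs take place on the complement of $\cM(X)$ in $\cM(\PP^n)$, which is why the singularities of $\cM(X)$ play no role. We stratify by dual graphs, as in \cite{GP}. On a fixed tree of rational curves we allow base points, as in Givental's linear sigma model \cite{Gi}. The condition of lying in $X$ then becomes a system of equations on an affine space, to which affine vanishing applies. Finally we remove the base points by stratification and inclusion--exclusion, a method which goes back to Segal \cite{Se} (see also \cite{DT}). The main point is an estimate, uniform in the tree, showing that the degrees gained in this way make up for those lost in dividing by the automorphisms of the tree.

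\section{Preliminaries}\label{prelim}

We fix a field of coefficients, which we omit from the notation. Let $Y$ be a separated Deligne--Mumford stack of finite type over $\CC$. Its cohomology with compact supports is that of the coarse moduli space, with coefficients in the derived direct image of the constant sheaf. We set
$$\nu(Y)=\inf\{j\mid H^j_c(Y)\neq0\},$$
with $\nu(Y)=\infty$ if all these groups vanish. The K\"unneth formula gives $\nu(Y\times Y')=\nu(Y)+\nu(Y')$. We collect the other standard properties that we need.

\begin{lemm}\label{formal}
\begin{itemize}
\item[1)] If $Y$ has a finite filtration by closed subsets whose strata satisfy $\nu\geq b$, then $\nu(Y)\geq b$.
\item[2)] If $Z\subset Y$ is closed, then $\nu(Y\setminus Z)\geq\min\{\nu(Y),\nu(Z)+1\}$, and $H^j_c(Y\setminus Z)\to H^j_c(Y)$ is injective for $j\leq\nu(Z)$.
\item[3)] Let $(Z_p)_{p\in P}$ be finitely many closed subsets of $Y$. Put $Z_T=\bigcap_{p\in T}Z_p$ and $Z_\emptyset=Y$. There is a spectral sequence
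$$E_1^{t,q}=\bigoplus_{T\subset P,\ |T|=t}H^q_c(Z_T)\ \Longrightarrow\ H^{t+q}_c\Big(Y\setminus\bigcup_pZ_p\Big).$$
\item[4)] If $Y$ maps to a variety and all the fibres satisfy $\nu\geq b$, then $\nu(Y)\geq b$. If $Y'\to Y$ is a finite \'etale Galois cover, then $\nu(Y)\geq\nu(Y')$.
\item[5)] If $Y'\to Y$ is a torsor under a connected linear algebraic group $\Gamma$, then $\nu(Y')=\nu(Y)+\nu(\Gamma)$, and the lowest nonzero group of $Y'$ is the tensor product of those of $Y$ and $\Gamma$.
\end{itemize}
\end{lemm}

\begin{proof}
Statements 1) and 2) follow from the long exact sequence of a closed subset. For 3), resolve the extension by zero of the constant sheaf on $Y\setminus\bigcup Z_p$ by the constant sheaves on the $Z_T$. Statement 4) follows from the Leray and Hochschild--Serre spectral sequences. In 5), the higher direct images with compact supports are constant because $\Gamma$ is connected, and the lower left corner of the Leray spectral sequence survives.
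\end{proof}

Let $\Aff$ be the group of affine transformations of the line. The groups $\Gm$ and $\Aff$ retract onto a circle, and $\PGL_2$ retracts onto $\mathrm{SO}(3)$. By Poincar\'e duality,
\begin{equation}\label{groups}
\nu(\Gm)=1,\qquad\nu(\Aff)=3,\qquad\nu(\PGL_2)=3,
\end{equation}
and in each case the lowest group has dimension one.

\begin{lemm}\label{affine}
If $U\subset\CC^D$ is the complement of the common zero set of $r$ polynomials, then $\nu(U)\geq D-r+1$.
\end{lemm}

\begin{proof}
The smooth variety $U$ is covered by $r$ affine open sets, all of whose intersections are affine. By the Andreotti--Frankel theorem and the Mayer--Vietoris spectral sequence, $H^i(U)=0$ for $i>D+r-1$. We conclude by Poincar\'e duality.
\end{proof}

By a \emph{tree} we mean a connected nodal projective curve of arithmetic genus $0$. A line bundle $L$ on a tree $C$ is determined by its multidegree. If this multidegree is nonnegative, then $h^0(C,L)=\deg L+1$. For $\sigma\in H^0(C,L)\otimes V$, we write $F(\sigma)=0$ if all the sections $F_a(\sigma)\in H^0(C,L^{d_a})$ vanish. The following lemma is where the number $\iota$ comes from.

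\begin{lemm}\label{forest}
Let $C_1,\dots,C_c$ be trees, with line bundles $L_i$ of nonnegative multidegrees, and put $e'=\sum\deg L_i$. Let $U$ be the set of $\sigma\in\bigoplus_iH^0(C_i,L_i)\otimes V$ with $F(\sigma)\neq0$. Then
$$\nu(U)\geq\iota e'+(N+1)c+1.$$
\end{lemm}

\begin{proof}
Apply Lemma \ref{affine} with $D=(n+1)(e'+c)$ and $r=|d|e'+sc$.
\end{proof}

\section{Proof of the main theorem}\label{main}

From now on we assume $\iota\geq3$. Since $N\geq n-|d|=\iota-1$, we have $N\geq2$.

\subsection{Sections on a fixed tree}
Let $C$ be a tree with finitely many marked smooth points. Let $P$ be the set of its \emph{special points}, that is, its nodes and marked points. We assume that $P\neq\emptyset$, so that every component $C_v$ contains a special point. We call $C_v$ a \emph{leaf} if it contains exactly one. We set
$$\alpha_v=\begin{cases}3&\text{if $C_v$ is a leaf},\\ 1&\text{if $C_v$ contains two special points},\\ 0&\text{otherwise}.\end{cases}$$
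Let $\Gamma_v$ be the group of automorphisms of $C_v$ fixing its special points. By (\ref{groups}) we have $\alpha_v=\nu(\Gamma_v)$.

Let $L$ be a line bundle of multidegree $\ee=(e_v)\geq0$, and put $|\ee|=\sum e_v$. We impose no stability condition. For a set $A$ of components, let $Y_A(\ee)$ be the set of $\sigma\in H^0(C,L)\otimes V$ such that
\begin{itemize}
\item[(i)] $F(\sigma)\neq0$;
\item[(ii)] $\sigma(p)\neq0$ for all $p\in P$;
\item[(iii)] $\sigma$ has no zero on $C_v$ for $v\in A$.
\end{itemize}
We write $Y(\ee)$ when $A$ consists of all the components. Finally we put
$$b(\ee)=N+\sum_{v\,:\,e_v>0}\alpha_v.$$

We first deal with base points at the special points. The second assertion of the next lemma will only be used in Section \ref{critical}.

\begin{lemm}\label{nodes}
We have $\nu(Y_\emptyset(\ee))\geq b(\ee)$. If $N\geq3$, the inequality is strict unless exactly one leaf has positive degree and this degree is $1$.
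\end{lemm}

\begin{proof}
For $T\subset P$, let $W_T\subset H^0(C,L)$ be the space of sections vanishing on $T$, and let $Z_T=\{\sigma\in W_T\otimes V\mid F(\sigma)\neq0\}$. By Lemma \ref{formal}, 3), it suffices to bound $|T|+\nu(Z_T)$ from below for every $T$. We may assume $W_T\neq0$, since otherwise $Z_T$ is empty.

Let $T'\supset T$ be the set of special points at which all sections in $W_T$ vanish. Discard the components on which all these sections vanish identically, and separate the remaining curve at the nodes in $T'$. We obtain trees $C_1,\dots,C_c$ with $c\geq1$. Let $L_i$ be the restriction of $L$ to $C_i$, twisted down by the points of $T'$ on $C_i$. A node joining a remaining component to a discarded one lies in $T'$, so sections of $L_i$ extend by zero. Therefore
$$W_T=\bigoplus_{i=1}^cH^0(C_i,L_i).$$
On every remaining component $C_v$, the corresponding bundle $L_i$ has a nonzero section, so its degree $e'_v$ there is nonnegative. Put $e'_v=0$ for the discarded components, and $e'=\sum e'_v$.

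We have $\dim W_T=e'+c$. Each point of $T$ imposes at most one linear condition, so $|T|\geq|\ee|+1-e'-c$. Together with Lemma \ref{forest}, this gives
$$|T|+\nu(Z_T)\geq|\ee|+(\iota-1)e'+Nc+2.$$
Hence
\begin{equation}\label{excess}
|T|+\nu(Z_T)-b(\ee)\ \geq\ N(c-1)+2+\sum_{v\,:\,e_v>0}\big(e_v+(\iota-1)e'_v-\alpha_v\big).
\end{equation}

Consider a term of the last sum. If $C_v$ is not a leaf, the term is nonnegative because $\alpha_v\leq1$. Let $C_v$ be a leaf with $e_v>0$. A nonzero section on $C_v$ which vanishes at its special point extends by zero to an element of $W_T$. So $C_v$ is not discarded, and $e'_v\geq e_v-1$. If $e'_v\geq1$, the term is at least $\iota-3\geq0$. Otherwise $e_v=1$ and the special point of $C_v$ lies in $T'$. In that case the term is $-2$, and $C_v$ is by itself one of the trees $C_i$.

Let $c_0\leq c$ be the number of leaves of this last kind. The right-hand side of (\ref{excess}) is at least
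$$N(c-1)+2-2c_0=(N-2)(c-1)+2(c-c_0)\geq0.$$
If $N\geq3$, equality forces $c=c_0=1$. Then the only component which is not discarded is a leaf of degree $1$. As no leaf of positive degree is discarded, there is no other such leaf.
\end{proof}

We next remove the other base points, one component at a time.

\begin{prop}\label{smooth}
For every set $A$ of components, $\nu(Y_A(\ee))\geq b(\ee)$. Moreover, if $v\notin A$ and $C_v$ is not a leaf of degree $1$, the map
$$H_c^{b(\ee)}(Y_{A\cup\{v\}}(\ee))\longrightarrow H_c^{b(\ee)}(Y_A(\ee))$$
is injective.
\end{prop}

\begin{proof}
We use induction on $|\ee|$, and then on $|A|$. The case $A=\emptyset$ is Lemma \ref{nodes}. Let $v\notin A$, and consider the closed subset
$$Z=Y_A(\ee)\setminus Y_{A\cup\{v\}}(\ee)$$
of $Y_A(\ee)$. It is empty if $e_v=0$. In general it is stratified by the degree $k\in\{1,\dots,e_v\}$ of the base divisor of $\sigma$ on $C_v$.

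Choose a coordinate on $C_v$ for which $\infty$ is a special point. By (ii), the base divisor is defined by a monic polynomial $g$ of degree $k$ which does not vanish at the other special points. These polynomials form the smooth affine variety $S_k=\Sym^k(C_v\setminus P)$. Let $\ee_k$ be obtained from $\ee$ by subtracting $k$ from $e_v$. Given $g\in S_k$ and a section $\sigma'$ of multidegree $\ee_k$, multiply $\sigma'$ by $g$ on $C_v$, and by the constant $g(p)$ on the branch of $C$ attached at each node $p$ of $C_v$, with the convention $g(\infty)=1$. This gives a section of multidegree $\ee$, and preserves conditions (i) and (ii). The $k$-th stratum $Z_k$ of $Z$ is thus homeomorphic to
\begin{equation}\label{stratum}
S_k\times Y_{A\cup\{v\}}(\ee_k).
\end{equation}
By induction, $\nu(Z_k)\geq\nu(S_k)+b(\ee_k)$.

The difference $b(\ee)-b(\ee_k)$ is $0$ if $k<e_v$ and $\alpha_v$ if $k=e_v$. If $C_v$ is not a leaf, then $\nu(S_k)\geq k\geq\alpha_v$. If $C_v$ is a leaf, then $S_k=\CC^k$ and $\nu(S_k)=2k$. It follows that $\nu(Z)\geq b(\ee)$, except when $C_v$ is a leaf of degree $1$, in which case $\nu(Z)\geq b(\ee)-1$. Both assertions now follow from Lemma \ref{formal}, 2).
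\end{proof}

\subsection{Proof of Theorem 2}\label{proofmain}
Put $\cU=\cM(\PP^n)\setminus\cM(X)$, so that $H^j_c(\cU)=H^j(\cM(\PP^n),\cM(X))$. We claim that, for every field of coefficients,
\begin{equation}\label{claim}
\nu(\cU)\geq N-1.
\end{equation}
The relative cohomology groups with integral coefficients are finitely generated. By the universal coefficient theorem, (\ref{claim}) implies that they vanish for $j\leq N-2$ and that the group of degree $N-1$ is torsion-free. Theorem 2 then follows from the exact sequence of the pair.

We stratify $\cU$ by the dual graph $\tau$ of the source curve, decorated with the markings and with the multidegree $\ee$. It suffices to prove (\ref{claim}) for each stratum $\cU_\tau$.

Assume first that the source has a special point. After a finite \'etale Galois cover of $\cU_\tau$, the dual graph is identified with $\tau$. This cover maps to the product of the moduli spaces of the pointed components having at least three special points. A point of this product determines a pointed tree $C$, and the fibre over it is the quotient stack
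$$\Big[\big(Y(\ee)/\Gm\big)\Big/\prod_v\Gamma_v\Big].$$
By stability, $\alpha_v=0$ whenever $e_v=0$, so that $b(\ee)=N+\sum_v\alpha_v$. By Lemma \ref{formal}, 5), the value of $\nu$ on this fibre is
\begin{equation}\label{fibre}
\nu(Y(\ee))-1-\sum_v\alpha_v=\nu(Y(\ee))-b(\ee)+N-1.
\end{equation}
This is at least $N-1$ by Proposition \ref{smooth}. Lemma \ref{formal}, 4) gives $\nu(\cU_\tau)\geq N-1$.

There remains the case where $m=0$ and the source is $\PP^1$. Let $U_e$ be the variety of morphisms $\PP^1\to\PP^n$ of degree $e$ whose image is not contained in $X$. Let $R_e$ be the quotient by $\Gm$ of the set of $\sigma\in H^0(\PP^1,\cO(e))\otimes V$ with $F(\sigma)\neq0$. By Lemma \ref{forest}, $\nu(R_e)\geq\iota e+N+1$. In particular $U_0=R_0=\PP^n\setminus X$ satisfies
\begin{equation}\label{classical}
\nu(\PP^n\setminus X)\geq N+1.
\end{equation}
For $e\geq1$, the complement of $U_e$ in $R_e$ is stratified by the products $\PP^k\times U_{e-k}$ with $1\leq k\leq e$. By induction on $e$ and Lemma \ref{formal}, 2), we get $\nu(U_e)\geq N+2$. Since $\cU_\tau=[U_e/\PGL_2]$ and $\nu(\PGL_2)=3$, we have again $\nu(\cU_\tau)\geq N-1$. \qed

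\begin{rema}
Apart from the inequality $N\geq2$, the assumption $\iota\geq3$ enters in Lemma \ref{nodes}, where a leaf of degree $1$ contributes $\iota$ and its automorphism group costs $3$. We do not know whether Theorem 2 holds for $\iota=2$. For hypersurfaces with $\iota\leq2$, the multiple covers of lines form additional irreducible components of the Kontsevich space (see \cite{St}).
\end{rema}

\section{The cohomology in the critical degree}\label{critical}

In this section the coefficients are rational, and $X$ is a smooth complete intersection with $N\geq3$. We put $h=\dim H^N(X)_{\prim}$, and denote by $K_m$ the cokernel of
$$H^{N-2}(\cM_{0,m}(\PP^n,e))\longrightarrow H^{N-2}(\cM_{0,m}(X,e)).$$
By Theorem 2, in order to prove Theorem 3 it suffices to show that $\dim K_m\leq h$ and that $\Phi$ induces an injection of $H^N(X)_{\prim}$ into $K_m$.

Let $\pi$ be the map forgetting the last marked point, which is the universal curve, and let $\zeta$ be the hyperplane class. The map $a\mapsto\frac1e\pi_*(\ev^*\zeta\cdot a)$ is a left inverse of $\pi^*$, compatible with restriction from $\PP^n$ to $X$. So $\pi^*\colon K_m\to K_{m+1}$ is injective. It is also compatible with $\Phi$, since contracted components do not contribute to $\Phi$. Both statements for $m+1$ therefore imply the same statements for $m$, and \emph{we may assume $m\geq3$}.

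\subsection{The strata which do not contribute}
We return to the notation of Section \ref{main}.

\begin{prop}\label{strict}
If some component of positive degree is not a leaf of degree $1$, then $\nu(Y(\ee))>b(\ee)$.
\end{prop}

\begin{proof}
Let $A_0$ be the set of components which are not leaves of degree $1$. We prove that $\nu(Y_A(\ee))>b(\ee)$ for all $A\supset A_0$, by induction on $|\ee|$ and then on $|A|$.

Suppose first that $A\neq A_0$, and choose $v\in A\setminus A_0$. By (\ref{stratum}), the complement of $Y_A(\ee)$ in $Y_{A\setminus\{v\}}(\ee)$ is $\CC\times Y_A(\ee_1)$, where $\ee_1$ is obtained by replacing $e_v=1$ with $0$. The induction hypothesis applies to $\ee_1$, so this complement satisfies $\nu\geq2+b(\ee_1)+1=b(\ee)$. We conclude by Lemma \ref{formal}, 2).

Suppose now that $A=A_0$. By Proposition \ref{smooth}, the group $H_c^{b(\ee)}(Y_{A_0}(\ee))$ injects into $H_c^{b(\ee)}(Y_\emptyset(\ee))$. By Lemma \ref{nodes}, we may therefore assume that there is exactly one leaf $C_w$ of positive degree, and that $e_w=1$.

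Among the other components of positive degree, choose one, $C_v$, at maximal distance from $C_w$. It is not a leaf. Let $p$ be the node of $C_v$ in the direction of $C_w$. The branches attached at the other nodes of $C_v$ have degree $0$. Delete these branches, and forget all the special points of $C_v$ except $p$. We obtain a new pointed tree on which $C_v$ is a leaf, so that $b$ has increased by $3-\alpha_v\geq2$. On the other hand the space $Y_{A_0}(\ee)$ has not changed. Indeed, sections extend uniquely to the deleted branches, and the conditions that we have dropped follow from the fact that $\sigma$ has no zero on $C_v$. Proposition \ref{smooth} for the new tree gives $\nu(Y_{A_0}(\ee))\geq b(\ee)+2$.
\end{proof}

\subsection{Lines through a common point}
Let $B\subset\cM(\PP^n)$ be the locus of stable maps all of whose noncontracted components are leaves of degree $1$. Since $m\geq3$, such a map consists of a contracted stable curve with $m+e$ marked points, to which $e$ lines are attached. Put
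$$I_e=\{(x,\ell_1,\dots,\ell_e)\in\PP^n\times G(2,V)^e\mid x\in\ell_i\text{ for all }i\},$$
and let $I_e(X)$ be the subset where all the $\ell_i$ lie in $X$. Then $B$ is closed, and its coarse moduli space is homeomorphic to $(\overline M_{0,m+e}\times I_e)/\Sy_e$.

\begin{prop}\label{upper}
We have $\dim K_m\leq h$.
\end{prop}

\begin{proof}
By Proposition \ref{strict} and (\ref{fibre}), we have $\nu(\cU\setminus B)\geq N$. Hence
$$K_m\ \subset\ H_c^{N-1}(\cU)\ \subset\ H^{N-1}_c(\cU\cap B).$$

Let $C$ be a tree consisting of a central component of degree $0$, carrying the marked points, and of $e$ leaves of degree $1$. Then $b(\ee)=N+3e$. A section is a tuple $(x,y_1,\dots,y_e)\in V^{e+1}$, where $x$ is its value on the central component. The set $Y_\emptyset(\ee)$ is defined by the conditions that $x\neq0$ and that some $F_a$ does not vanish identically on some $\langle x,y_i\rangle$. The set $Y(\ee)$ is the complement in $Y_\emptyset(\ee)$ of the closed subsets $Z_i=\{y_i\in\CC x\}$.

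Dividing $Y(\ee)$ by $\Gm$ and then by $\Aff^e$, we obtain $I_e\setminus I_e(X)$, compatibly with the action of $\Sy_e$. By Proposition \ref{smooth} and Lemma \ref{formal}, 5), we have $\nu(I_e\setminus I_e(X))\geq N-1$, and
$$H_c^{N+3e}(Y(\ee))\simeq H_c^{N-1}(I_e\setminus I_e(X))\otimes\chi$$
for some one-dimensional representation $\chi$ of $\Sy_e$. By the K\"unneth formula, $H^{N-1}_c(\cU\cap B)$ is the invariant part of $H_c^{N-1}(I_e\setminus I_e(X))$. It is therefore enough to show that $\chi$ has multiplicity at most $h$ in $H_c^{N+3e}(Y(\ee))$.

Consider the $\Sy_e$-equivariant spectral sequence of Lemma \ref{formal}, 3) for the $Z_i$. For $T\subset\{1,\dots,e\}$ we have $Z_T\simeq\CC^{|T|}\times Y_\emptyset(\ee_T)$, where $\ee_T$ has degree $0$ on the leaves in $T$ and degree $1$ on the other leaves. By Lemma \ref{nodes},
$$|T|+\nu(Z_T)\geq3|T|+N+3(e-|T|)=N+3e,$$
and the inequality is strict unless $|T|=e-1$. Thus $H_c^{N+3e}(Y(\ee))$ is a subquotient of a sum of $e$ spaces permuted transitively by $\Sy_e$. Each of them is isomorphic to $H_c^{N+3}(Y')$, where
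$$Y'=\{(x,y)\in U'\mid x\neq0\},\qquad U'=\{(x,y)\in V^2\mid F|_{\langle x,y\rangle}\neq0\}.$$
By Frobenius reciprocity, the multiplicity of $\chi$ is at most $\dim H_c^{N+3}(Y')$.

Lemma \ref{forest} gives $\nu(U')\geq\iota+N+2>N+3$. The complement $U'\setminus Y'$ is a $\Gm$-torsor over $\PP^n\setminus X$. Using (\ref{classical}), we obtain
$$H_c^{N+3}(Y')\simeq H_c^{N+2}(U'\setminus Y')\simeq H_c^{N+1}(\PP^n\setminus X)=H^{N+1}(\PP^n,X),$$
and the last group has dimension $h$.
\end{proof}

\subsection{Injectivity of the Abel--Jacobi map}
The next proposition completes the proof of Theorem 3. The computation on the variety of lines is the one of \cite{BD}, arranged so that $F(X)$ need not be smooth or of the expected dimension.

\begin{prop}\label{lower}
Let $\alpha\in H^N(X)_{\prim}$. If $\Phi(\alpha)$ is the restriction of a class on $\cM(\PP^n)$, then $\alpha=0$.
\end{prop}

\begin{proof}
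Write $I=I_1$, with projections $p\colon I\to G(2,V)$ and $q\colon I\to\PP^n$. Let $\Sigma$ be the tautological subbundle on $G(2,V)$. We denote by $\zeta$, $l$ and $c_2$ the pull-backs to $I$ of the hyperplane class, of $c_1(\Sigma^*)$ and of $c_2(\Sigma^*)$. They satisfy $\zeta^2=l\zeta-c_2$.

On the $\PP^1$-bundle $I(X)\to F(X)$, we can write $q^*\alpha=\zeta\,p^*\alpha_1+p^*\alpha_2$, where $\alpha_1=p_*q^*\alpha$. Since $\alpha$ is primitive, $\zeta\,q^*\alpha=0$. This gives $\alpha_2=-l\alpha_1$, and hence
$$q^*\alpha=(\zeta-l)\,p^*\alpha_1\qquad\text{on }I(X).$$

Fix a stable curve with $m+e$ marked points. Sending $(x,\ell)$ to the stable map which contracts this curve to $x$, with $e$ copies of $\ell$ attached, defines a morphism $I\to\cM(\PP^n)$. It maps $I(X)$ to $\cM(X)$, and the pull-back of $\Phi(\alpha)$ to $I(X)$ is $e\,p^*\alpha_1$. Our assumption therefore implies that there is a class $\gamma\in H^N(I)$ which agrees with $q^*\alpha$ on $I(X)$.

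On $I$, consider the vector bundle
$$E=\bigoplus_{a=1}^s\ker\big(p^*\Sym^{d_a}\Sigma^*\to q^*\cO(d_a)\big)$$
of rank $|d|$. The forms $F_a$ define a section of $E$ on $q^{-1}(X)$, whose zero locus is $I(X)$. So $c_{|d|}(E)$ lifts to a class on $q^{-1}(X)$ with supports in $I(X)$. As $q^*\alpha-\gamma$ vanishes on $I(X)$, we get
$$c_{|d|}(E)\cdot(q^*\alpha-\gamma)=0\qquad\text{on }q^{-1}(X).$$
On a fibre $\PP^{n-1}$ of $q$, the $a$-th summand of $E$ is filtered with quotients $\cO(1),\dots,\cO(d_a)$. Also $|d|+\iota-2=n-1$. Multiplying by $l^{\iota-2}$ and integrating over the fibres of $q$, we find
$$\Big(\prod_ad_a!\Big)\,\alpha=q_*\big(c_{|d|}(E)\,l^{\iota-2}\,\gamma\big)\big|_X.$$
The right-hand side comes from $\PP^n$. A primitive class of degree $N$ which comes from $\PP^n$ is zero.
\end{proof}

\section{Picard groups}\label{picard}

\subsection{Picard numbers}
The Picard number is the rank of the image of $c_1\colon\Pic\to H^2$. The coarse moduli space of $\cM(\PP^n)$ is a unirational projective variety with quotient singularities, so $H^i(\cM(\PP^n),\cO)=0$ for $i>0$. By the exponential sequence and GAGA,
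\begin{equation}\label{ambient}
c_1\colon\Pic\cM(\PP^n)\xrightarrow{\ \sim\ }H^2(\cM(\PP^n),\ZZ).
\end{equation}
Part 1) of Theorem 4 follows at once from (\ref{ambient}) and Theorem 2.

Let now $X$ be a smooth complete intersection of dimension $4$. The map $\Phi$ is a morphism of mixed Hodge structures of type $(-1,-1)$. By Theorem 3 and (\ref{ambient}), the first Chern class of a line bundle on $\cM(X)$ is therefore the sum of a class from $\cM(\PP^n)$ and of $\Phi(\alpha)$, where $\alpha$ is a primitive Hodge class.

Conversely, let $\alpha$ be a primitive Hodge class. Since $X$ is a fourfold covered by lines, $\alpha$ is algebraic \cite{CM}. So $\alpha=\ch_2(\xi)$ for some $\xi\in K_0(X)\otimes\QQ$ with $\ch_0(\xi)=\ch_1(\xi)=0$. The Riemann--Roch theorem for the local complete intersection morphism $\pi$ gives $\Phi(\alpha)=c_1(\det R\pi_*\ev^*\xi)$. Thus the Picard number is $\rho_{e,m}+r$.

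The complete intersection fourfolds with $\iota\geq3$ are $\PP^4$, the quadrics, the cubics and the intersections of two quadrics. A very general cubic fourfold has no nonzero primitive Hodge class (see \cite{BD}). In the other three cases the primitive cohomology is of type $(2,2)$, and has dimension $0$, $1$ and $7$ respectively. This proves part 2).

\subsection{Normality}
Let $X\subset\PP^n$ be a very general hypersurface of degree $3\leq d\leq n-2$, so that $N\geq4$. We use the following theorem of Riedl and Yang. Property c) is what they call being \emph{layered}; they establish it in order to prove a) and b).

\begin{theo}[\cite{RY}]\label{RY}
For every $e\geq1$:
\begin{itemize}
\item[a)] $\cM_{0,0}(X,e)$ is an irreducible local complete intersection stack of dimension $\mu_e=\iota e+N-3$;
\item[b)] $\ev\colon\cM_{0,1}(X,e)\to X$ is flat, with fibres of dimension $\iota e-2$;
\item[c)] if $e\geq2$, every irreducible component of every fibre of $\ev$ contains a map with reducible source.
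\end{itemize}
\end{theo}

The boundary of $\cM_{0,0}(X,e)$ is the union of the images of the stacks
\begin{equation}\label{boundary}
\cM_{0,1}(X,e_1)\times_X\cM_{0,1}(X,e_2),\qquad e_1+e_2=e,\quad e_1,e_2\geq1.
\end{equation}
It is the support of a Cartier divisor restricted from $\cM_{0,0}(\PP^n,e)$.

\begin{lemm}\label{divisor}
For every divisor $D\subset X$, we have $\dim\cM_{0,0}(D,e)\leq\mu_e-2$.
\end{lemm}

\begin{proof}
We use induction on $e$. The variety $F(X)$ is smooth and irreducible, and has Picard number $1$ (\cite{DM}, \cite[Theorem 3]{J}). The lines through a point of $X\setminus D$ form a projective family of dimension $\iota-2\geq1$, which is disjoint from $F(D)$. Since every nonzero effective divisor on $F(X)$ is ample, $F(D)$ contains no divisor. This is the case $e=1$.

Let $e\geq2$, and suppose that $Z\subset\cM_{0,0}(D,e)$ is irreducible and closed, of dimension at least $\mu_e-1$. The universal curve over $Z$ has a component of dimension at least $\mu_e$, which $\ev$ maps into $D$. The nonempty fibres of this map have dimension at least $\mu_e-(N-1)=\iota e-2$. By b), they contain irreducible components of fibres of $\ev$. By c), $Z$ meets the boundary, and it does so in dimension at least $\mu_e-2$.

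On the other hand, this intersection is covered by the parts of (\ref{boundary}) where the first curve lies in $D$. By b) and the induction hypothesis, they have dimension at most
$$(\mu_{e_1}-2+1)+(\iota e_2-2)=\mu_e-3.$$
This is a contradiction.
\end{proof}

\begin{prop}\label{normal}
The stack $\cM_{0,m}(X,e)$ is normal.
\end{prop}

\begin{proof}
By \cite[Theorem II.3.11]{K}, there is a divisor $D\subset X$ containing all the nonfree rational curves of degree at most $e$. If no noncontracted component of a stable map $f\colon C\to X$ is mapped into $D$, then $f^*T_X$ is globally generated on every component. Hence $H^1(C,f^*T_X)=0$, and the stack is smooth at $f$.

Take $m=0$ first. If some component of $C$ is mapped into $D$, then either the whole of $C$ or some node of $C$ is mapped into $D$. The first locus has codimension at least $2$ by Lemma \ref{divisor}. By (\ref{boundary}) and b), the second has dimension at most
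$$(N-1)+(\iota e_1-2)+(\iota e_2-2)=\mu_e-2.$$
So the maps with $H^1(C,f^*T_X)\neq0$ form a locus of codimension at least $2$.

The forgetful morphisms are flat families of nodal curves, and do not change $H^1(C,f^*T_X)$. For every $m$, the stack $\cM_{0,m}(X,e)$ is therefore a local complete intersection which is smooth in codimension $1$. It is normal by Serre's criterion.
\end{proof}

\subsection{Proof of Theorem 4, part 3)}
Let $M$ be the coarse moduli space of $\cM(X)$. It is a normal projective variety by Proposition \ref{normal}, and $H^1(M,\QQ)=0$ by Theorem 2. By the exponential sequence, $\Pic^0(M)$ is the vector group $H^1(M,\cO_M)$. It is also projective, because $M$ is normal \cite[Theorem 9.5.4]{Kl}. Hence
$$H^1(\cM(X),\cO)=H^1(M,\cO_M)=0,$$
and $c_1\colon\Pic\cM(X)\to H^2(\cM(X),\ZZ)$ is injective.

If $N\geq5$, we conclude by (\ref{ambient}) and Theorem 2. If $N=4$, then $X$ is a very general cubic fourfold. By part 2), the first Chern class of any line bundle on $\cM(X)$ has a nonzero multiple in the image of $H^2(\cM(\PP^5),\ZZ)$. By Theorem 2, the restriction map is injective with torsion-free cokernel, so the class itself lies in this image. We conclude again by (\ref{ambient}). \qed

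\end{document}
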